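\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{theoremA}{Theorem A (No Denjoy Theorem)}
\newtheorem*{theoremB}{Theorem B (Average Jacobian)}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\bA}{\mathbb A}
\newcommand{\bS}{\mathbb S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
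\newcommand{\Tube}{\operatorname{Tube}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[An analytic Denjoy attractor]{Analyticity but no Denjoy theorem for
attracting circles of annulus maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a real-analytic diffeomorphism of a closed annulus into itself
whose attractor is a Jordan curve carrying a Denjoy counterexample: there are no
periodic points, and an arc wanders. This answers a question asked by
G.~R.~Hall in 1983, and shows that the theorems of Denjoy and Yoccoz do not
extend to attracting circles in two dimensions. The example is a skew product,
cubic in the fibre. It is obtained by an infinite sequence of parabolic
renormalizations, each prescribed by an arbitrarily small analytic perturbation.
\end{abstract}

\maketitle

\section{Preliminaries}

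\subsection{Introduction}

The rigidity theory of circle maps starts from a topological fact. A $C^2$ circle
diffeomorphism without periodic points is conjugate to a rotation \cite{Den}.
If critical points are allowed, this fails in the class $C^\infty$ \cite{Hall1},
but Yoccoz proved that it holds for all real-analytic homeomorphisms
\cite{Yoc1}. In this paper we ask whether analyticity has the same effect when
the circle is an attractor in two dimensions.

Let $\TT=\RR/\ZZ$ and $\bA=\TT\times[-1,1]$. For a diffeomorphism $F$ of $\bA$
into its interior, the \emph{attractor} is
\[
 \Lambda(F)=\bigcap_{n\ge0}F^n(\bA).
\]
Gaidashev and Yampolsky \cite{GY} used renormalization to find analytic
dissipative perturbations of critical circle maps whose attractors are circles.
Gaidashev and Lilja \cite{GL}, extending the theory of \cite{dCLM}, showed that
such circles are not smoothly rigid: the average Jacobian obstructs smooth
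conjugacy. The dynamics on these circles is nevertheless topologically conjugate
to a rotation.

Hall \cite{Hall2} constructed a $C^\infty$ annulus diffeomorphism with an
attracting invariant circle on which there are neither periodic nor dense
orbits. He asked whether the diffeomorphism can be real-analytic. The question
was recently taken up by Kong, Massetti and Wang \cite{KMW}, who found analytic
dissipative twist maps with non-$C^1$ invariant graphs, and left the existence of
wandering intervals open. We give a positive answer to Hall's question.

Put $\bS_h=\{x\in\CC/\ZZ:|\Im x|<h\}$, and consider the maps
\begin{equation}\label{eq:F}
 F(x,y)=\bigl(f(x),\,P(x,y)+v(x)\bigr),\qquad
 P(x,y)=e^{-\sin(4\pi x)/20}\,y-\frac{y^3}{10}.
\end{equation}

\begin{theoremA}
For every $H>0$ and $\eps>0$ there are real-symmetric holomorphic maps $f$ and
$v$ on $\bS_H$, with $|f-\mathrm{id}|+|v|<\eps$, such that \eqref{eq:F} is a
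real-analytic diffeomorphism of $\bA$ into its interior with the following
properties. The attractor $\Lambda(F)$ is a Jordan curve, $F$ has no periodic
points, and $\Lambda(F)$ contains a vertical segment whose iterates are pairwise
disjoint. In particular, no orbit is dense in $\Lambda(F)$.
\end{theoremA}

The invariant of \cite{dCLM,GL} separates these attractors from the critical
circles.

\begin{theoremB}
A map as in Theorem A has a unique invariant probability measure. Both of its
Lyapunov exponents vanish, so that the average Jacobian is equal to $1$.
\end{theoremB}

Thus the example is not area-contracting, and the question remains open for
area-contracting maps. Unlike Hall's curve, ours is not claimed to be Lipschitz,
and we do not prescribe the rotation number.

The base map $f$ is a limit of circle maps with four parabolic orbits. The fibre
maps contract over two of these orbits, and have a repelling point over the other
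two. After the parabolic orbits are destroyed, trajectories undergo a long
contraction followed by a long expansion. An exponentially small change of $v$
made between the two then appears in the first return map as an arbitrary
function. This allows us to prescribe the next renormalization. The expansion
also amplifies all errors, so at each step two invariant curves must coincide
\emph{exactly}. We achieve this by solving a $\bar\partial$-problem whose
singularities are kept outside $\bS_H$.

Several ingredients are borrowed. Successive approximation by maps of growing
period goes back to \cite{AK}. The surgery on the base is that of Yoccoz
\cite{Yoc2}. The passage through a perturbed parabolic point is the parabolic
implosion of Douady and Lavaurs \cite{Dou}, which was used in skew products to
create wandering domains in \cite{ABDPR}. Choosing an invariant graph first and
reading off the forcing afterwards is a device of Herman \cite{Her}. Continuous
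fibred Denjoy constructions appear in \cite{BCJL}. The analytic wandering domains
of \cite{BB} come from horseshoes, which are absent here.

\subsection{Conventions}\label{sec:conv}

We fix $H$. The \emph{height} of $x$ is $|\Im x|$. Functions on $\bS_h$ are
identified with their periodic lifts, and a map is \emph{real} if it commutes
with complex conjugation. We call $v$ the \emph{forcing}.

If $f$ is a diffeomorphism of $\TT$ and $|v|<1/100$ on $\TT$, then $F$ embeds
$\bA$ in its interior, and $1/2<\partial_yP<2$ on $\bA$. The fibres of
$\Lambda(F)$ are intervals $[\ell^-(x),\ell^+(x)]$. Every neighborhood of
$\Lambda(F)$ contains the attractors of all nearby maps.

We use the following classical facts.
\begin{itemize}
\item[(i)] (Mergelyan, see \cite{Gam}.) Let $K\subset\CC/\ZZ$ be compact, with no
bounded complementary component. A continuous function on $K$ which is
holomorphic in the interior of $K$ is a uniform limit of trigonometric
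polynomials.
\item[(ii)] Holomorphic line bundles and affine line bundles over $\bS_h$ are
trivial \cite{For}. If the bundle is real, and oriented over $\TT$, the
trivialization can be chosen real and orientation preserving.
\item[(iii)] For a bounded, compactly supported $\sigma$, the Cauchy transform
$\cC\sigma(x)=\int\cot\pi(x-x')\,\sigma(x')\,dA(x')$ is bounded and continuous on
the cylinder, and $\bar\partial\cC\sigma=\sigma$.
\item[(iv)] (Non-stationary linearization.) Let $g_n$ be holomorphic maps of a
small disc, uniformly close to a contracting linear isomorphism, and let $y_n$,
$y_n'$ be two orbits. Then $(y_n'-y_n)/(g_{n-1}\circ\dots\circ g_0)'(y_0)$
converges geometrically, with uniform constants, to a univalent function of
$y_0'$. A change of $y_0$ changes this function by an affine map.
\end{itemize}
Finally, $\chi(t)$ is a fixed smooth real function of $\Re t$, supported in
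$|\Re t|<1$, with $\sum_{l\in\ZZ}\chi(t+l)=1$.

\subsection{Tubes of analytic flows}

Let $X$ be a real trigonometric polynomial, non-negative on $\TT$. We regard it
as a vector field, and denote its flow for complex time $t$ by $X^t$. When it is
defined, we put
\[
 \Tube(X,h)=\{X^{i\tau}(x):x\in\TT,\ |\tau|\le h\}.
\]
The field $iX$ crosses $\TT$ only upwards, so a non-constant trajectory of $iX$
meets $\TT$ at most once. Hence, for $x_0$ in an arc between two consecutive
zeros, $t\mapsto X^t(x_0)$ maps the strip $|\Im t|\le h$ univalently onto the
part of the tube over this arc. The parts over different arcs are disjoint.

A field is \emph{standard} if
\[
 X(x)=V(x)(\cos4\pi x-\cos4\pi s)^2,\qquad \tfrac1{10}<s<\tfrac16,
\]
where $V$ is an even real trigonometric polynomial of period $1/2$, positive on
$\TT$. Its four double zeros cut $\TT$ into four arcs. The $j$-th arc is the one
containing $(j-1)/4$, and we speak of \emph{odd} and \emph{even} arcs.

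For example, the flow of $\cos^24\pi x$ adds $4\pi t$ to $\tan4\pi x$. Its tube
is defined for $4\pi h<1$, and has maximal height $r$, where
$\tanh4\pi r=4\pi h$. This height is attained over the points of $\frac14\ZZ$.

\begin{lem}\label{lem:tube}
Let $1<h_*<k$, and let $\cN$ be a neighborhood of
\[
 \Sigma=\TT\cup\{x:\Re x\in\{\tfrac14,\tfrac34\},\ |\Im x|\le h_*+1\}.
\]
There are a standard field $X$ and times $0<\tau_0<\tau_1$ with the following
properties. The set $\Tube(X,\tau_1)$ is defined, and $X^{i\tau_1}(3/4)$ has
height greater than $k+2$. The set $\Tube(X,\tau_0)$ lies in $\cN$. Its maximal
height is $h_*$, and is attained over both even arcs.
\end{lem}

\begin{proof}
Let $\cD$ be the union of $\bS_a$ and the two rectangles
$|\Re x\mp1/4|<a'$, $|\Im x|<k+3$. For small $a$ and $a'$, the part of $\cD$ of
height at most $h_*$ lies in $\cN$. Let $\phi:\bS_r\to\cD$ be the real conformal
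map commuting with $x\mapsto-x$ and $x\mapsto x+1/2$ and fixing $0$. As
$a'\to0$, it tends to the identity uniformly on $|\Re x|\le1/6$, by
Carath\'eodory's theorem and reflection.

Push $\cos^24\pi x$ forward by $\phi$. The tubes of the new field are compact
subsets of $\cD$, and their odd parts avoid the two rectangles. The imaginary
time trajectory of $3/4$ runs up to the top of $\cD$. Fix a time $\tau_1$ at
which its height exceeds $k+2$. Divide the field by
$(\cos4\pi x-\cos4\pi s)^2$, where $s=\phi(1/8)$, and approximate the quotient
on a large compact subannulus of $\cD$ by a trigonometric polynomial with the
same symmetries. The three properties above persist up to time $\tau_1$. Let
$\tau_0$ be the first time at which the tube reaches height $h_*$.
\end{proof}

\subsection{Parabolic rings}

The base maps of our construction have an iterate which is a flow in a suitable
chart. We also require that every perturbation of this flow comes from a
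perturbation of the map.

\begin{defn}\label{def:ring}
A \emph{ring} is a real holomorphic map $f$ on $\bS_{H+3}$, close to the
identity, together with a standard field $X$, numbers $h>10$, $k$, $k'$, integers
$q\ge1$, $q'$, $m$, and a chart $\Xi$. The chart is a real, locally univalent map
into the cylinder, increasing on the real line. It is defined near the part of
the lift of $\Tube(X,h)$ which lies over $[-1,2]$. We put
\[
 \varphi_j(t)=\Xi\bigl(X^t(\tfrac{j-1}4)\bigr),\qquad
 x^j_n(t)=f^n(\varphi_j(t)),\qquad |\Im t|\le h,
\]
and require the following.
\begin{itemize}
\item[(R1)] $\Xi\circ X^1=f^q\circ\Xi$ and $\Xi(x+1)=f^{q'}(\Xi(x))$. The full
orbits of the points in the image of the tube form a compact set $\Omega(f)$ with
$\TT\subset\Omega(f)\subset\bS_{H+2}$. All coincidences among these orbits are
consequences of the two relations.
\item[(R2)] For even $j$, the point $x^j_m(t)$ has height greater than $H$ when
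$|\Re t|\le2$ and $h-5\le|\Im t|\le h$.
\item[(R3)] $\Tube(X,h)\subset\bS_{k-1}$, and $|X^t-\mathrm{id}|<1/10$ on
$\bS_{k+2}$ for $|t|\le5$. The map $t\mapsto X^t(3/4)$ is univalent on the
rectangle $|\Re t|\le5$, $|\Im t|\le k'$, and sends its horizontal sides outside
the closure of $\bS_{k+2}$.
\item[(R4)] For every real holomorphic $g$ uniformly close to $X^1$ on $\bS_k$,
there are $f^g$ and $\Xi^g$ which satisfy the two relations of (R1) with $g$ in
place of $X^1$. They are Lipschitz functions of $g$ in the uniform norms, equal
to $f$ and $\Xi$ for $g=X^1$.
\end{itemize}
\end{defn}

Thus $x^j_{n+q}(t)=x^j_n(t+1)$. On $\TT$ the map $f$ has exactly four periodic
orbits, all parabolic of period $q$. We call them $e_1,c_1,e_2,c_2$, in the order
of the zeros $-s$, $s$, $\frac12-s$, $\frac12+s$. The orbits $x_n^j(t)$ form the
$j$-th \emph{connection}. Connection $2i-1$ goes from $e_i$ to $c_i$, and
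connection $2i$ from $c_i$ to $e_{i+1}$, where $e_3=e_1$.

For small $d>0$, the time one map of $d\cos^24\pi x$ is a ring. Here $q=1$,
$q'=m=0$, $k=H+3$, $f^g=g$, $\Xi$ is the projection, and $h$ is chosen so that
the tube has maximal height $H+1$.

\begin{lem}\label{lem:glue}
Let $f$ be a ring. Let $Y$ be a real field close to $X$ in a fixed finite
dimensional space of trigonometric polynomials, and $\Theta$ a real holomorphic
map close to the identity on $\bS_{k'+1}$. Cut $\bS_{k+1}$ along the curve
$Y^{i\tau}(3/4)$, and glue it back so that the point $Y^t(3/4)$ on the incoming
side is identified with $Y^{\Theta(t)}(3/4)$ on the outgoing side. There is a
real holomorphic chart $\alpha$ of the glued surface in which $Y^1$ becomes a map
$g(Y,\Theta)$ defined on $\bS_k$. Both $\alpha$ and $g$ are Lipschitz functions
of $(Y,\Theta)$, and equal $\mathrm{id}$ and $X^1$ at $(X,\mathrm{id})$.
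\end{lem}

\begin{proof}
We glue along collars $|\Re t|<4$, which cross the cylinder by (R3). The gluing
map commutes with $Y^1$, so $Y^1$ descends to the new surface. Interpolating
between $t$ and $\Theta(t)$ with a cutoff in $\Re t$ identifies this surface
with the old cylinder. Its complex structure becomes a small symmetric Beltrami
coefficient, which we set equal to zero outside $\bS_{k+1/2}$. The coefficient is
a Lipschitz function of $(Y,\Theta)$ in $L^\infty$. The normalized solution of
the Beltrami equation depends holomorphically on the coefficient \cite{AB}, and
gives $\alpha$.
\end{proof}

We now open the parabolic orbits. Choose trigonometric polynomials $X_j\ge0$
equal to $1$ at the zero of $X$ in $(\frac{j-1}4,\frac j4)$, and to $0$ at the
other three. For small comparable $\eps_j>0$, the flow of $X+\sum\eps_jX_j$ takes
$(j-1)/4$ to $j/4$ in time $(C_j+o(1))\eps_j^{-1/2}$. By the
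Poincar\'e--Miranda theorem, these four times can be made equal to any large
integers $T=(T_1,\dots,T_4)$ with bounded ratios. Call the resulting field $Y_T$,
so that $Y_T=X+O(|T|^{-2})$, and put $Y_\infty=X$. With $g=g(Y_T,\Theta)$, define
\[
 f_{T,\Theta}=f^g,\qquad
 \varphi^T_j(t)=\Xi^g\circ\alpha\bigl(Y_T^t(\tfrac{j-1}4)\bigr),\qquad
 |\Re t|\le3,\quad |\Im t|\le h-1.
\]
For $j=4$ we use the incoming side of the cut. We say that $\varphi_j^T(t)$ lies
on \emph{section} $j$ and has \emph{phase} $t$.

The maps $f_{T,\Theta}$ and $\varphi_j^T$ differ from $f_{\infty,\Theta}$ and
$\varphi_j^\infty$ by $O(|T|^{-2})$. The latter tend to $f$ and $\varphi_j$ as
$\Theta\to\mathrm{id}$, and $f_{\infty,\Theta}$ still has four parabolic orbits
and four connections. For finite $T$,
\begin{equation}\label{eq:return}
 f_{T,\Theta}^{\,qT_j}\circ\varphi_j^T=\varphi_{j+1}^T\quad(j=1,2,3),\qquad
 f_{T,\Theta}^{\,qT_4-q'}\circ\varphi_4^T=\varphi_1^T\circ\Theta .
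\end{equation}
Only bounded imaginary times are involved, so the tubes of $Y_T$ converge to
those of $X$, and the orbits in \eqref{eq:return} stay close to $\Omega(f)$. By
(R1) and compactness, they visit the sections only at the times given by
\eqref{eq:return} and by $f_{T,\Theta}^q\varphi_j^T(t)=\varphi_j^T(t+1)$. So the
return map on phases is $\Theta$, and the return time is $N=q\sum T_j-q'$.

\begin{prop}\label{prop:ring}
Let $X'$, $\tau_0$, $\tau_1$ be given by Lemma~\ref{lem:tube}, applied with
$h_*=h-4$ and with $k'+1$ in place of $k$. Put $X_d=dX'$, $\Theta=X_d^1$ and
$h_d=\tau_0/d$. If $d$ is small and $T$ is then large, $f_{T,\Theta}$ is a ring
of period $N$, with field $X_d$, chart $\varphi_1^T$ and $h_d$ in place of $h$.
\end{prop}

\begin{proof}
The new values of $q'$, $k$ and $k'$ are $q$, $k'+1$ and $\tau_1/d$. Property
(R1) follows from \eqref{eq:return} and the remarks after it, (R3) holds for
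small $d$, and (R4) is obtained by letting $\Theta$ vary.

For (R2), choose an integer $l$ such that, for even $j$, the points
\begin{equation}\label{eq:top}
 X_d^{\,l+\tau}(\tfrac{j-1}4),\qquad |\Re\tau|\le2,\quad
 h_d-5\le|\Im\tau|\le h_d+2,
\end{equation}
lie within $O(d)$ of points of height $h-4$. Their heights belong to
$(h-5,h-3)$. By the old property (R2), an orbit with such a phase has height
greater than $H$ at the $m$-th step after section $2$. So the new value of $m$ is
$lN+qT_1+m$.
\end{proof}

\section{Renormalization for skew products over rings}

\subsection{Admissible maps}

A complex orbit of \eqref{eq:F} is \emph{regular} if $\partial_yP\ne0$ along it.

\begin{defn}
A map \eqref{eq:F} is \emph{admissible} if $f$ is a ring, the forcing is real and
holomorphic near $\overline{\bS_H}\cup\Omega(f)$, $|v|<1/100$ on $\TT$, and the
following conditions hold.
\begin{itemize}
\item[(A1)] The return map of a fibre over $c_i$ has one fixed point in $[-1,1]$,
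and that of a fibre over $e_i$ has three. All of them are hyperbolic. We call the
first one \emph{attracting}, and the middle one of the three \emph{repelling}.
\item[(A2)] Over each even connection there is a real holomorphic family of
regular orbits $(x_n^j(t),\gamma_n^j(t))$, $|\Im t|\le h$, going from the
attracting to the repelling orbit, with $\gamma^j_{n+q}(t)=\gamma^j_n(t+1)$.
\item[(A3)] Over each odd connection there is a real continuous family of regular
orbits going from the repelling to the attracting orbit, parametrized by the
segments $\Re t\in\{\frac14,\frac34\}$, $|\Im t|\le h-3$.
\end{itemize}
\end{defn}

The map $F_0$ with $v=0$ over the time one map of $d\cos^24\pi x$ is admissible.
Indeed, $\partial_yP(\cdot,0)$ equals $e^{1/20}$ at $e_i$ and $e^{-1/20}$ at
$c_i$, and the line $y=0$ provides (A2) and (A3).

Consider the fibre orbits over $x_n^{2i-1}(t)$. By (iv), those which tend to the
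repelling orbit as $n\to-\infty$ form an affine line. Those which tend to the
attracting orbit as $n\to+\infty$ are mapped to another affine line. The shift by
$q$ identifies the lines for $t$ and $t+1$. By (ii), we obtain real holomorphic
coordinates $z$ and $u$ on these lines, periodic in $t$ and increasing for real
$t$.

Let $U^i_n(t,z)$ be the orbit with coordinate $z$. Let
$\cO_i\subset\bS_h\times\CC$ be the open set of $(t,z)$ for which it is regular
and tends to the attracting orbit. The \emph{transition map}
\[
 \Phi_i:\cO_i\to\CC,\qquad \Phi_i(t,z)=u,
\]
is holomorphic, and $\Phi_i':=\partial_z\Phi_i\neq0$.

\begin{lem}\label{lem:Phi}
The set $\cO_i$ contains $\TT\times\RR$. The following holds uniformly for
$t\in[-2,2]$.
\begin{itemize}
\item[(a)] $\Phi_i(t,\cdot)$ is bounded and increasing on $\RR$, and
$U^i_0(t,z)\to\ell^\pm(\varphi_{2i-1}(t))$ as $z\to\pm\infty$. These limits depend
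continuously on $t$, and on the map under perturbations which keep the four
parabolic orbits.
\item[(b)] For every $\delta>0$ there is $\theta>0$ such that, if
$|z-z'|\le3\theta(1+|z|)$, then
\[
 \sup_n|U^i_n(t,z)-U^i_n(t,z')|<\delta,\qquad
 |\Phi_i'(t,z)/\Phi_i'(t,z')-1|<\delta .
\]
In particular, $\Phi'_i(t,z)\to0$ as $z\to\pm\infty$.
\end{itemize}
\end{lem}

\begin{proof}
By (A1), all orbits in $\bA$ over an odd connection tend to the attracting orbit,
so $u$ is defined and bounded on them. An orbit with its whole past in $\bA$
tends backwards to one of the three periodic orbits over $e_i$. The two outer
ones attract, so each is the backward limit of exactly one orbit, and this orbit
persists under perturbation. These two orbits bound the fibre of the attractor.
This proves (a).

For bounded $z$, statement (b) follows from continuity and (iv). For large $|z|$,
consider the time at which the orbit of $z$ first reaches a fixed small distance
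from the repelling orbit. By (iv), the orbits of $z$ and $z'$ are then
$O(\theta)$ apart. Their distance decreases geometrically backwards in time. It
also decreases geometrically forwards, apart from a bounded number of steps,
since the orbits first follow an outer periodic orbit over $e_i$ and then the
attracting orbit over $c_i$. So the sum of the distances is $O(\theta)$, and this
sum bounds the distortion. The last claim follows because $\Phi_i$ is bounded.
\end{proof}

\subsection{The splitting of a connection}\label{sec:split}

Let $j$ be even. By (ii), there is a real holomorphic solution without zeros of
\[
 \omega^j_{n+1}=\partial_yP(x^j_n,\gamma^j_n)\,\omega^j_n,\qquad
 \omega^j_{n+q}(t)=\omega^j_n(t+1).
\]
By (A1), $|\omega_n^j|$ grows exponentially as $n\to\pm\infty$. For a bounded
function $v$, define a pair of periodic functions by
\[
 (\cM v)_j(t)=\sum_{n\in\ZZ}\frac{v(x_n^j(t))}{\omega^j_{n+1}(t)},\qquad j=2,4 .
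\]

Suppose that a sequence of holomorphic fibre maps, written in terms of the
displacement $w$ from some reference sequence, has the form
\begin{equation}\label{eq:near}
 w\longmapsto\frac{\omega_{n+1}}{\omega_n}\,w+v_n+O(\eps_n+|w|^2)
\end{equation}
on a fixed disc, where $\sup\eps_n$ and $\|v\|=\sup|v_n|$ are small. Long
compositions of these maps contract for $n<0$, and their inverses contract for
$n>0$. So there are a small orbit $w^-_n$, $n\le0$, and a small orbit $w_n^+$,
$n\ge0$. They are unique if the time interval is infinite. If it is finite, we
require $w^\mp=0$ at its ends. The \emph{splitting} is
$\Delta=(w_0^--w_0^+)/\omega_0$.

By induction, $|w_n^\pm|\le C\sum_l(\|v\|+\eps_l)e^{-c|n-l|}$ for some $c>0$.
Variation of constants then gives, after decreasing $c$,
\begin{equation}\label{eq:split}
 \Delta=\sum_n\frac{v_n}{\omega_{n+1}}
 +O\Bigl(\|v\|^2+\sum_n\eps_ne^{-c|n|}\Bigr).
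\end{equation}
In our applications, passing from $t$ to $t+1$ shifts time by $q$. Following the
two orbits for $q$ steps, we get
\begin{equation}\label{eq:defect}
 |\Delta(t+1)-\Delta(t)|\le C\bigl(\|v\|+\sup\eps_n\bigr)|\Delta(t)|+\rho .
\end{equation}
Here $\rho=0$ for an infinite time interval. For a finite one, $\rho$ is the
effect of moving its ends by $q$ steps.

The next lemma is where (R2) is used: it keeps the singularities of the forcing
outside $\bS_H$. It is proved in Appendix~\ref{app}.

\begin{lem}\label{lem:R}
Let $0<\eta<h$. There is a bounded linear operator $R$, from pairs
$\psi=(\psi_2,\psi_4)$ of bounded Borel functions on $\bS_\eta$ to bounded Borel
functions on $\bS_{H+3}$, which preserves reality and satisfies $\cM R\psi=\psi$.
The function $R\psi$ is holomorphic except at the points $x^j_m(t)$ with $j$
even and $|\Re t|\le1$, for which $|\Im t|=\eta$ or $\psi_j$ is not holomorphic
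near $t$.

For the perturbed base maps $f_{\infty,\Theta}$ with $\Theta\to\mathrm{id}$, there
are uniformly bounded operators $\tilde R$ with the same properties relative to
the perturbed orbits, except that $\cM\tilde R\psi=\psi+o(1)\|\psi\|$. Here $\cM$
is computed along the perturbed orbits with the unperturbed weights. The same
holds for $f_{T,\Theta}$ as a perturbation of $f_{\infty,\Theta}$, when
$T\to\infty$ and the sum is taken between two consecutive odd sections.
\end{lem}

\begin{lem}\label{lem:close}
Let $Q=\{|\Re t|<2,\ |\Im t|<\eta\}$. There are $c_0,C>0$ with the following
property. Let $\psi\mapsto\Delta_\psi$ be a real holomorphic map from the ball of
radius $r$ in $H^\infty(\bS_\eta)^2$ to $H^\infty(Q)^2$, with
$\|\Delta_\psi-\psi\|\le c_0r$. Then there is a real $\psi$ such that
\[
 \|\psi\|\le C\|\Delta_0\|,\qquad
 \|\Delta_\psi\|\le C\sup_{t,\,t+1\in Q}|\Delta_\psi(t+1)-\Delta_\psi(t)| .
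\]
\end{lem}

\begin{proof}
For $\Delta\in H^\infty(Q)$, put
\[
 \Pi\Delta=\sum_l(\chi\Delta)(\cdot+l)
 -\cC\Bigl(\mathbf 1_{\bS_\eta}\sum_l(\Delta\,\bar\partial\chi)(\cdot+l)\Bigr).
\]
This is a bounded holomorphic function on $\bS_\eta$. Since $\sum\chi(t+l)=1$,
we have $\|\Pi\Delta-\Delta\|\le C\sup|\Delta(t+1)-\Delta(t)|$. The holomorphic
map $\psi\mapsto\psi-\Pi\Delta_\psi=\Pi(\psi-\Delta_\psi)$ is bounded by $Cc_0r$.
For small $c_0$, the Cauchy estimates make it a $\frac12$-contraction of the ball
of radius $r/2$. Its fixed point is real, satisfies the first bound, and has
$\Pi\Delta_\psi=0$, which gives the second.
\end{proof}

\begin{cor}\label{cor:theta}
Let $F$ be admissible. For $\Theta$ close to the identity there is a map
$F_\Theta$ with base $f_{\infty,\Theta}$ which satisfies (A1), and satisfies (A2)
for $|\Im t|<h-1$. Its forcing is holomorphic near $\overline{\bS_H}$ and along
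these connections, and tends to that of $F$ as $\Theta\to\mathrm{id}$.
\end{cor}

\begin{proof}
Add $\tilde R\psi$ to the forcing, with $\eta=h-1$, and use $\gamma_n^j(t)$ as the
reference sequence. Then $\sup\eps_n\to0$. By \eqref{eq:split},
Lemma~\ref{lem:close} applies for a small fixed $r$, and gives $\psi\to0$. By
\eqref{eq:defect}, $\|\Delta_\psi\|\le o(1)\|\Delta_\psi\|$, so the splitting
vanishes.
\end{proof}

\subsection{Defining the renormalization}

Fix $\Theta$. From now on $U^i$, $\Phi_i$, $\cO_i$, $\gamma^j$ and $\omega^j$
refer to $F_\Theta$; Lemmas~\ref{lem:Phi} and~\ref{lem:R} apply to it with $h-1$
in place of $h$. Let $\lambda_1,\lambda_3<1$ be its attracting multipliers over
$c_1,c_2$, and $\lambda_2,\lambda_4>1$ its repelling multipliers over $e_2,e_1$.
For a large parameter $\nu$ and fixed integers $n_2,n_4\ge0$, put
\[
 T_j=\lfloor\nu/|\log\lambda_j|\rfloor+n_j,\qquad n_1=n_3=0 .
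\]
The contraction near $c_i$ and the expansion near $e_{i+1}$ are then of orders
$e^{-\nu}$ and $e^{\nu}$. The next proposition says that the passage through both
is affine in the limit, with a translation part that we are free to choose.

\begin{prop}\label{prop:ren}
There is $C_0$ with the following property. Given $n_2$ and $n_4$, there are a
sequence $\nu\to\infty$, real holomorphic functions $a_1,a_2$ without zeros on
$\bS_{h-2}$, with
\[
 C_0^{-1}\le a_i/\lambda_{2i}^{n_{2i}}\le C_0\quad\text{on }\TT,
\]
and maps $F_{\nu,b}$ with base $f_{T,\Theta}$. Their forcing is a real affine
function of a pair $b=(b_1,b_2)$ of bounded Borel functions on $\bS_{h-2}$.
Uniformly for bounded $b$, the following holds.
\begin{itemize}
\item[(a)] The difference between the forcings of $F_{\nu,b}$ and $F_\Theta$
tends to zero uniformly. It is holomorphic except at the points
$f_{T,\Theta}^m\varphi_j^T(t)$ with $j$ even and $|\Re t|\le1$, for which
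$|\Im t|=h-2$ or $b$ is not holomorphic near $t$.
\item[(b)] Let an orbit cross section $2i-1$ with phase $t$, where
$|\Re t|\le3/2$ and $|\Im t|\le h-3$, and with fibre coordinate $y$. Suppose
$(t,y)$ lies in a fixed compact set of points attracted to the attracting orbit
by $F_\Theta$, and let $u$ be the corresponding coordinate. For each fixed
$n\in\ZZ$, the fibre coordinate $n$ steps after the next odd section is
\[
 U^2_n\bigl(t,\,a_1(t)u+b_1(t)\bigr)+o(1)\quad\text{or}\quad
 U^1_n\bigl(\Theta(t),\,a_2(t)u+b_2(t)\bigr)+o(1),
\]
for $i=1$ or $i=2$ respectively.
\item[(c)] Two orbits as in (b) with the same phase are $O(e^{-cl})$ apart when
they are at least $l$ steps from both odd sections.
\end{itemize}
\end{prop}

\begin{proof}
\emph{Step 1: the splitting.} Count time from the even section, and let $t\in Q$,
with $\eta=h-2$. Fix a large $K_0$. Consider the stretch of the base orbit from
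$K_0$ steps after one odd section to $K_0$ steps before the next. As the
reference sequence take $\gamma_n^{2i}(t)$ for $|n|\le\sqrt\nu$, and the fibre
coordinates of the attracting or the repelling periodic orbit of $F_\Theta$ at
the other times.

Then \eqref{eq:near} holds, and $\sup\eps_n$ is as small as we like if $K_0$ and
$\nu$ are large. The base is perturbed by $O(\nu^{-2})$, and the derivative of
$f^q$ is close to $1$ near the parabolic orbits. Hence
$\eps_n=O(\nu^{-2}e^{c|n|/2})$. By \eqref{eq:split}, the splitting is
$O(\nu^{-2})$. Add $\tilde R\psi$ to the forcing and apply Lemma~\ref{lem:close}.
We obtain a correction of size $O(\nu^{-2})$. Let $y^-$ and $y^+$ be the two
half-orbits of the corrected map, and $\Delta^0$ their splitting.

\emph{Step 2: the derivatives.} We claim that the fibre derivatives along $y^-$
and $y^+$ are comparable to $\lambda_{2i-1}^{T_{2i-1}}$ and
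$\lambda_{2i}^{T_{2i}}$. The constants do not depend on $n_2$, $n_4$ once $\nu$
is large.

Near a zero of $X$, let $\xi_l$ be the successive positions of the base orbit
under $Y_T^1$, measured from that zero. The $q$-step fibre map is
$G(\xi_l,\cdot)+O(\nu^{-2})$, where $G$ is holomorphic and independent of $\nu$.
Let $\hat y(\xi)$ be the hyperbolic fixed point of $G(\xi,\cdot)$ under
consideration. We have $\xi_{l+1}-\xi_l=O(|\xi_l|^2+\nu^{-2})$, and the sum of
these quantities is bounded. By hyperbolicity, $\sum|y_l-\hat y(\xi_l)|=O(1)$.
So the logarithm of the derivative is
\[
 T_j\log\lambda_j+\mathrm{const}\cdot\sum_l\xi_l+O(1).
\]
Now $Y_T(\xi)=(A\xi^2+\eps_j)(1+O(\xi))$, so $\int\xi\,d\xi/Y_T(\xi)$ over a fixed
symmetric interval is bounded. Thus $\sum\xi_l=O(1)$ for real $t$. The imaginary
part of $t$ changes $\xi_l$ by $O(|\xi_l|^2+\nu^{-2})$, which is summable. The
claim follows.

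In particular, $\rho=O(e^{-\nu})$ in \eqref{eq:defect}. Lemma~\ref{lem:close}
then gives $\Delta^0=O(e^{-\nu})$.

\emph{Step 3: the passage.} Add a further term $e^{-\nu}\tilde R\psi$ to the
forcing, where $\psi$ is a bounded Borel pair. Apply \eqref{eq:split} with $y^\mp$
as the reference sequence, and with their own weights. These weights converge to
$\omega_n$, with uniform exponential growth. So the splitting becomes
\[
 \Delta^0+e^{-\nu}\bigl(\psi_{2i}+o(1)\bigr).
\]
The derivatives in Step 2 change by a factor $1+O(\nu e^{-\nu})$.

Near the start of the stretch, $y^-$ converges to an orbit of $F_\Theta$ with some
coordinate $u^-(t)$. Near the end, $y^+$ converges to an orbit with some
coordinate $z^+(t)$. Apply (iv) along $y^-$, and to the inverse maps along $y^+$.
The convergence in (iv) is uniform in $\nu$, so these linearizing coordinates
converge to affine functions of $u$ and of $z$. Thus an orbit entering with
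coordinate $u$ is displaced from $y^-$ at the even section by
$a^-(t)(u-u^-+o(1))$. A displacement $w=O(e^{-\nu})$ from $y^+$ at that section
leads to the coordinate $z^++a^+(t)w+o(1)$. Here $a^\mp$ are holomorphic on $Q$,
positive for real $t$, and comparable to the derivatives of Step 2. Altogether,
\[
 z=a^+a^-u+\bigl[z^+-a^+a^-u^-+a^+\omega_0\Delta^0\bigr]
 +e^{-\nu}a^+\omega_0\,\psi_{2i}+o(1).
\]
The three coefficients are bounded holomorphic functions, and the first and the
last are bounded away from zero. Along a subsequence they converge locally
uniformly to functions $a_i$, $\beta_i$, $\kappa_i$. The limits are periodic,
since the phases $t$ and $t+1$ describe the same orbit.

Taking $\psi_{2i}=(b_i-\beta_i)/\kappa_i$ proves (b). Part (a) follows from
Lemma~\ref{lem:R}. Part (c) follows from the uniform contraction along $y^-$, and
of the inverse maps along $y^+$.
\end{proof}

\section{A model for the renormalized map}\label{sec:model}

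\subsection{The base of the model}\label{sec:base}

Let $F$ be admissible. The $z$-coordinates of the orbits in (A3) are continuous
functions on two vertical segments. Extend them by real values to $\TT$, and
approximate by (i). We obtain real trigonometric polynomials whose graphs lie in
the sets $\cO_i$ of $F$, over the closure of some neighborhood
$\cN\subset\bS_{h-2}$ of the set $\Sigma$ with $h_*=h-4$.

Apply Proposition~\ref{prop:ring} with this $\cN$. Take $d$ small, put
$\Theta=X_d^1$, and pass to $F_\Theta$. We may assume that
$\Tube(X_d,h_d+2)\subset\cN\cap\bS_{h-3}$.

Orbits going from a repelling to an attracting orbit persist under perturbation.
So, keeping their fibre coordinates at one fixed large negative time, we obtain
real holomorphic functions $Z_i^0(t)$ with $(t,Z_i^0(t))\in\cO_i$ for $F_\Theta$.
They are defined for $t\in\cN$, $|\Re t|<3/2$. They need not be periodic, and will
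be used on one arc at a time.

In this section, ``arc'' refers to the field $X_d$. Let $\cK$ be the union of
$\TT$, the parts of $\Tube(X_d,h_d+2)$ over the even arcs, and the curves
\begin{equation}\label{eq:hairs}
 \{X_d^\tau(t_0):\Re\tau=l,\ |\Im\tau|\le h_d+2\},\qquad
 t_0\in\{0,\tfrac12\},\quad l\in\tfrac14+\tfrac12\ZZ .
\end{equation}
This set is compact and $\Theta$-invariant, and its complement has no bounded
component. The \emph{window} is $W=\{X_d^\tau(0):-\frac1{20}<\tau<\frac1{20}\}$.

\subsection{The fibre maps of the model}

Suppose that $Z_1$, $Z_2$ are real continuous functions on $\cK$, holomorphic in
its interior, with $(t,Z_i(t))\in\cO_i$. Put
\begin{equation}\label{eq:b}
 b_1=Z_2-a_1\Phi_1(\cdot,Z_1),\qquad b_2=Z_1\circ\Theta-a_2\Phi_2(\cdot,Z_2).
\end{equation}
Write $w=z_1-Z_1(t)$ and $\zeta=z_2-Z_2(t)$, where $z_i$ is the $z$-coordinate on
connection $2i-1$. The limit return map of Proposition~\ref{prop:ren} becomes
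$(t,w)\mapsto(\Theta(t),\cG_t(w))$, where
\begin{equation}\label{eq:model}
\begin{aligned}
 \zeta&=a_1(t)\bigl[\Phi_1(t,Z_1(t)+w)-\Phi_1(t,Z_1(t))\bigr],\\
 \cG_t(w)&=a_2(t)\bigl[\Phi_2(t,Z_2(t)+\zeta)-\Phi_2(t,Z_2(t))\bigr].
\end{aligned}
\end{equation}
We call this map the \emph{model}. It preserves $w=0$. Its attractor is the set
of real points with bounded full orbits.

\begin{prop}\label{prop:model}
Given $M>1$ and $\theta>0$, one can choose $n_2$, $n_4$, numbers $D$, $L$, $K$,
and functions $Z_1$, $Z_2$ as above, such that $|\cG_t(w)|\le D$ for real
$(t,w)$,
\begin{equation}\label{eq:L}
 L-D-2>M+(2D+2)/\theta,
\end{equation}
and the following holds.
\begin{itemize}
\item[(M1)] At the left end of each odd arc, $\cG_t$ has exactly three real fixed
points. They are hyperbolic, and $w=0$ is the middle one. At the right end,
$\cG_t$ is a contraction of $[-D,D]$.
\item[(M2)] Over the even arcs the attractor is $w=0$. Over the closed odd arcs,
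outside $\bigcup_{l=0}^K\Theta^{-l}(W)$, we have $|Z_1|\ge L$, and
$|\zeta|\le\theta$ on the attractor.
\item[(M3)] On the first arc, $Z_1\le-L$ to the left of $W$ and $Z_1\ge L$ to the
right of $W$. Over the closed left half of $W$ the lower end of each fibre of the
attractor has $z_1\le-M$. Over the closed right half the upper end has
$z_1\ge M$.
\end{itemize}
\end{prop}

\begin{proof}
\emph{Step 1: the constants.} Let $t_*$ be the left end of an odd arc; the
choices depending on $t_*$ are made for both odd arcs. By Lemma~\ref{lem:Phi},
$\Phi_2'(t_*,\cdot)$ attains its maximum at some point $z_*$. Put
\[
 \Psi(\zeta)=\frac{\Phi_2(t_*,z_*+\zeta)-\Phi_2(t_*,z_*)}{\Phi_2'(t_*,z_*)} .
\]
This function is bounded and analytic, with $0<\Psi'\le\Psi'(0)=1$. So it is
strictly concave just to the right of $0$ and strictly convex just to the left,
and $\Psi(\zeta)/\zeta$ is bounded away from $1$ outside any neighborhood of $0$.
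Fix $\kappa\in(0,1)$ so small that $(1+\kappa)\Psi$ has exactly three fixed
points, all hyperbolic and in $(-\theta,\theta)$.

Choose $n_4$ so large that for all real $t$ and $\zeta$
\begin{equation}\label{eq:grow2}
 a_2(t)\,|\Phi_2(t,z_*+\zeta)-\Phi_2(t,z_*)|\ge M\min(|\zeta|,1).
\end{equation}
Let $B$ bound $|u|$ on all orbits in $\bA$ over the odd connections, and put
$D=2BC_0\lambda_4^{n_4}$. Choose $L$ satisfying \eqref{eq:L}.

Take $t=t_*$ and $(Z_1,Z_2)=(z,z_*)$, and write the model as a map $g_z$ of the
variable $\zeta$. Then $g_z(0)=0$, and by Lemma~\ref{lem:Phi}(b),
\[
 g_z'(\zeta)=\mu(z)\Psi'(\zeta)(1+o(1))\quad\text{as }z\to-\infty,\qquad
 \mu(z)=a_1a_2\Phi_1'(t_*,z)\Phi_2'(t_*,z_*).
\]
The error is uniform in $\zeta$, and does not depend on $a_1$. So there is
$L_0\ge L$, independent of $n_2$, such that for $z\le-L_0$:
\begin{itemize}
\item if $\mu(z)\le1+\kappa$, then $g_z$ maps $[-\theta,\theta]$ into its
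interior;
\item if $\mu(z)=1+\kappa$, then $g_z$ has exactly three fixed points, all
hyperbolic and in $(-\theta,\theta)$.
\end{itemize}
Now choose $n_2$ so large that $\mu(-L_0)>2$ and, for all real $t$ and $w$,
\begin{equation}\label{eq:grow1}
 a_1(t)\,|\Phi_1(t,-L+w)-\Phi_1(t,-L)|\ge\min(2|w|,1).
\end{equation}
This fixes $a_1$ and $a_2$. Let $L'>L_0$ be the largest number with
$\mu(-L')=1+\kappa$. Finally, let $L''>L'$ be so large that, whenever
$Z_1=\pm L''$, the model contracts $[-D,D]$ and $|w|\le D$ implies
$|\zeta|<\theta$. This is possible because $\Phi_1'\to0$.

\emph{Step 2: the odd arcs.} On each closed odd arc put $Z_2=z_*$. Let $Z_1$
decrease from $-L'$ to $-L''$ on a very short interval starting at $t_*$, and
equal $-L''$ on the rest of the arc. Since $\mu\le1+\kappa$ on $(-\infty,-L']$,
every step along the arc preserves the condition $|\zeta|\le\theta$, if the
interval is short enough. The fibre of the attractor over $t_*$ satisfies this
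condition strictly. So it holds on the attractor over the whole arc.

\emph{Step 3: the window.} We modify $Z_1$ on the first arc. As $l\to\infty$, the
fibres of the attractor over $\Theta^{-l}(\overline W)$ converge to the fibre
over $t_*$. So they contain a fixed interval $|w|\le e$. Take $K$ large, with
$2^Ke\ge M$, and let $W_0=\{X_d^\tau(0):-\frac1{40}\le\tau\le\frac1{40}\}$.

For $1\le l\le K$, raise $Z_1$ inside $\Theta^{-l}(W)$ so that it equals $-L$ on
$\Theta^{-l}(W_0)$ and remains at most $-L$. Inside $W$, let $Z_1$ increase from
$-L''$ to $L''$, with $Z_1(0)=0$ and $|Z_1|\ge M$ outside $W_0$. To the right of
$W$ put $Z_1=L''$.

By \eqref{eq:grow2} and \eqref{eq:grow1}, $|\cG_t(w)|\ge\min(2|w|,M)$ on each set
$\Theta^{-l}(W_0)$. So the fibres over $W_0$ contain $|w|\le M$. All fibres
contain $w=0$, and (M3) follows. The modification does not affect orbits before
they enter one of the sets $\Theta^{-l}(W)$. After they leave $W$ we have
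$Z_1=L''$, so again $|\zeta|<\theta$. This proves (M1), and (M2) on the odd arcs.

\emph{Step 4: extension to $\cK$.} All but finitely many of the curves
\eqref{eq:hairs} are so short that we may let $Z_i$ be constant on them. On each
of the others, move $Z_i$ from its value at the real point to $Z_i^0$ within a
very small height, and let it equal $Z_i^0$ from there on. Since $\cO_i$ is open
and contains $\TT\times\RR$, the graph of $Z_i$ stays in $\cO_i$.

Over an even arc with ends $t_-$ and $t_+$, let $\tau$ be the flow time, and put
\[
 Z_i=Z_i^0+\sum_\pm\bigl(Z_i(t_\pm)-Z_i^0(t_\pm)\bigr)
 \frac{1+\tanh(\pm\eps\tau-1/\eps)}2 .
\]
This function is holomorphic, and has the prescribed limits at $t_\pm$. As
$\eps\to0$, the fractions are within $o(1)$ of $[0,1]$, and they are $o(1)$
except very near the corresponding ends. So the graph lies in $\cO_i$ for small
$\eps$. Backward orbits in an even arc tend to a point where the model contracts
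$[-D,D]$. Hence the attractor over this arc is $w=0$.
\end{proof}

\section{Attractors of admissible maps}

For an admissible map, put $p=\varphi_1(0)$ and
$I=\varphi_1((-\frac1{20},\frac1{20}))$. The point $p$ divides $I$ into a left
and a right half. The inductive step makes the attractor thin, except near a
finite piece of the orbit of $p$, where it creates a jump.

\begin{prop}\label{prop:step}
Let $F$ be admissible and $\delta>0$. There are admissible maps $\hat F$,
arbitrarily close to $F$ on $\bS_H$, of arbitrarily large period, and with
$\hat I$ in an arbitrarily small neighborhood of $p$, with the following
properties.
\begin{itemize}
\item[(G1)] For some $\hat K$, the fibres of $\Lambda(\hat F)$ are shorter than
$\delta$ outside $\bigcup_{|n|\le\hat K}\hat f^n(\hat I)$.
\item[(G2)] Over $\overline I\setminus\hat I$, the fibres of $\Lambda(\hat F)$
are shorter than $\delta$. They lie within $\delta$ of $\ell^-(x)$ to the left of
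$\hat I$, and within $\delta$ of $\ell^+(x)$ to the right.
\item[(G3)] On the closed left half of $\hat I$ we have
$|\hat\ell^--\ell^-(p)|<\delta$, and on the closed right half
$|\hat\ell^+-\ell^+(p)|<\delta$.
\end{itemize}
\end{prop}

\begin{proof}
Pass to $F_\Theta$ as in Section~\ref{sec:base}, with $d$ small. By
Lemma~\ref{lem:Phi}(a), the functions $\ell^\pm$ on $\overline I$ change
arbitrarily little. Choose $M$ so that, for $|t|\le1$ and $\pm z\ge M$, the point
$U_0^1(t,z)$ is within $\delta/4$ of the corresponding end of the fibre. Choose
$\theta$ from Lemma~\ref{lem:Phi}(b), with $\delta/2$ in place of $\delta$. Take
the model of Proposition~\ref{prop:model}.

\emph{Step 1: approximating the model.} By (i), approximate the functions
\eqref{eq:b} on $\cK$ within $\varrho>0$ by real trigonometric polynomials
$b_1^\varrho$, $b_2^\varrho$. Consider the maps $F_{\nu,b}$ with
\[
 b=(b_1^\varrho,\ b_2^\varrho+\beta),\qquad\|\beta\|\le1 .
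\]
Fix $n_0$ so large that $U^i_{-n_0}(t,\cdot)$ is univalent on a large disc. Define
the coordinate $z_i$ of an orbit of $F_{\nu,b}$ by declaring its fibre coordinate
$n_0$ steps before section $2i-1$ to be $U^i_{-n_0}(t,z_i)$. We use phases with
$|\Re t|\le1$; passing from $t$ to $t+1$ changes $z_i$ by $o(1)$.

By Proposition~\ref{prop:ren}(b), if $\nu$ is large depending on $\varrho$, the
return map is
\begin{equation}\label{eq:actual}
 (t,w)\longmapsto\bigl(\Theta(t),\ \cG_t(w)+\beta(t)+O(\varrho)\bigr).
\end{equation}
This holds for $t\in\cK$ and $w$ in a fixed small disc. For real $t$, it holds in
a complex neighborhood of $[-D-1,D+1]$. The constants depend only on the model.

\emph{Step 2: making the new connections exact.} Over the even arcs, the model
has the regular orbits $w=0$. By (M1), they go from an attracting to a repelling
fixed point. So Section~\ref{sec:split} applies to the model, with base $\Theta$,
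period $1$ and $\eta=h_d+1$. Let $R$ be the operator of Lemma~\ref{lem:R} for the
model, with the points \eqref{eq:top} in the role of $x^j_m$. Put $\beta=R\psi$,
where $\psi\in H^\infty(\bS_\eta)^2$ is small.

By \eqref{eq:actual} and \eqref{eq:split}, the splitting of $F_{\nu,b}$ over the
new even connections is
\[
 \Delta_\psi=\psi+O(\varrho+\|\psi\|^2).
\]
It is holomorphic in $\psi$. It is also holomorphic in the flow time $\tau\in Q$,
because these orbits avoid the singularities of $\beta$, and hence those of the
forcing. For small $\varrho$, Lemma~\ref{lem:close} gives a real
$\psi=O(\varrho)$, and by \eqref{eq:defect} we have $\Delta_\psi=0$. Let $\hat F$
be the resulting map. As $\varrho\to0$, with $\nu$ large enough, $\hat F$ tends to
$F_\Theta$ and its return map tends to the model.

\emph{Step 3: admissibility.} The base is a ring by Proposition~\ref{prop:ring}.
The singularities of $\beta$ are among the points \eqref{eq:top} with
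$|\Im\tau|=h_d+1$, and have heights in $(h-5,h-3)$. By
Proposition~\ref{prop:ren}(a) and (R2), the new singularities of the forcing
therefore have height greater than $H$. The tube $\Tube(X_d,h_d)$ lies in
$\bS_{h-3}$ and avoids the singularities of $\beta$. So the forcing is
holomorphic near $\Omega(\hat f)$.

By Proposition~\ref{prop:ren}(b) and the choice of $D$, every orbit in
$\Lambda(\hat F)$ has $|w|\le D+o(1)$ at every return. The convergence in
\eqref{eq:actual} is $C^1$ by the Cauchy estimates, so (A1) follows from (M1).
Condition (A2) was established in Step 2.

Over the curves \eqref{eq:hairs}, the model orbits $w=0$ are regular, and go from
the repelling to the attracting fixed point. Take the orbit of $\hat F$ with
$w=0$ over the phase $X_d^\tau(t_0)$, where $\Re\tau\in\{\frac14,\frac34\}$, and
continue it backwards by the local inverse branches. By hyperbolicity at both
ends, it stays close to the model orbit and has the required limits. This gives
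(A3).

\emph{Step 4: the attractor.} Every real base orbit crosses the sections, and
$\hat I=\varphi_1^T(W)$. Bounded full orbits of \eqref{eq:actual} accumulate only
on orbits of the model. So the crossings of $\Lambda(\hat F)$ lie in an
arbitrarily small neighborhood of the attractor of the model.

Consider a phase $t$ outside $\bigcup_{l=0}^K\Theta^{-l}(W)$. By (M2), the
$z_2$-coordinates of the fibre fill an interval of length less than $3\theta$.
The $z_1$-coordinates fill an interval of length $o(1)$, unless $|Z_1(t)|>L-1$.
In the latter case they lie within $D+1$ of $Z_1(t)$. By \eqref{eq:L},
Lemma~\ref{lem:Phi}(b) applies to both intervals.

Choose $l_0$ so that the bound in Proposition~\ref{prop:ren}(c) is less than
$\delta$ for $l\ge l_0$. Within $l_0$ steps of an odd section crossed with such a
phase $t$, the fibres are shorter than $\delta/2+o(1)$, by
Proposition~\ref{prop:ren}(b). All other long fibres would have to lie within
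$l_0$ steps of a crossing with phase in some $\Theta^{-l}(W)$. This proves (G1),
with $\hat K=(K+2)N$.

The points of $\overline I$ have phases in $[-\frac1{16},\frac1{16}]$, inside the
first arc. By (M3) and \eqref{eq:L}, the fibres to the left of $W$ have
$z_1<-M$, and those to the right have $z_1>M$. The choice of $M$ gives (G2).

Finally, the ends of the model fibres over $\overline W$ lie on the orbits which
tend backwards to the two outer fixed points in (M1). These fixed points attract,
so the ends of the fibres of $\Lambda(\hat F)$ converge to them. Since $W$ has
length $O(d)$, (G3) follows from (M3), the choice of $M$, and the continuity of
$\ell^\pm$ at $p$.
\end{proof}

\section{No Denjoy theorem}

\begin{proof}[Proof of Theorem A]
Start from $F_0$, with $d$ small. Apply Proposition~\ref{prop:step} repeatedly,
with numbers $\delta_n$, to obtain admissible maps $F_n$. Denote their data by
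$I_n$, $p_n$, $K_n$, $\ell_n^\pm$, and put $y_n^\pm=\ell_n^\pm(p_n)$. We have
$y_0^-<y_0^+$. Choose the $\delta_n$ so that
\[
 \delta_{n+1}\le2^{-K_n-1}\delta_n,\qquad 2\sum\delta_n<y_0^+-y_0^- .
\]
By (G3), $|y^\pm_{n+1}-y_n^\pm|<\delta_{n+1}$. So $y_n^\pm\to y^\pm$, with
$y^-<y^+$.

Take $I_{n+1}$ so close to $p_n$ that $\overline{I_{n+1}}\subset I_n$, the
lengths tend to zero, and $|\ell_n^\pm-y_n^\pm|<\delta_n$ on
$\overline{I_{n+1}}$. By (G1)--(G3), for $n\ge1$ the map $F_{n+1}$ has the
following properties, if it is close enough to $F_n$.
\begin{enumerate}
\item The base map $f$ has no periodic points of period at most $n$.
\item The fibres of the attractor are shorter than $\delta_n$ outside
$\bigcup_{|l|\le K_n}f^l(I_n)$.
\item Over $\overline{I_n}\setminus I_{n+1}$, the fibres are shorter than
$\delta_{n+1}$. They lie within $4\delta_n$ of $y_n^-$ to the left of $I_{n+1}$,
and within $4\delta_n$ of $y_n^+$ to the right.
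\item Over $\overline{I_{n+1}}$, the fibres lie in
$(y_n^--\delta_n,\,y_n^++\delta_n)$.
\end{enumerate}
These conditions are open, by the upper semicontinuity of the attractor. So we
can make the later perturbations so small that $F_n$ converges uniformly on
$\bS_H$ to a map $F$, arbitrarily close to $F_0$, which satisfies (1)--(4) for
every $n$. It is a real-analytic diffeomorphism of $\bA$ into its interior. By
(1), it has no periodic points.

Let $\{x_*\}=\bigcap I_n$. By (3), the fibres of $\Lambda(F)$ converge to $y^-$ as
$x\uparrow x_*$, and to $y^+$ as $x\downarrow x_*$. By (4), and since
$\Lambda(F)$ is closed, the fibre over $x_*$ is
\[
 J=\{x_*\}\times[y^-,y^+].
\]
The map $F$ preserves both orientations. So at every point of the orbit of $x_*$,
the fibres on the left converge to the lower end of the fibre, and those on the
right to the upper end.

All other fibres are points. Suppose that $x$ is not in the orbit of $x_*$, and
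that its fibre is longer than $\delta_n$. By (2), $x=f^l(x')$ with $x'\in I_n$
and $|l|\le K_n$. Since $x'\ne x_*$, we have $x'\in I_r\setminus I_{r+1}$ for
some $r\ge n$. By (3), the fibre over $x$ is shorter than
$2^{K_n}\delta_{r+1}<\delta_n$, a contradiction.

Form a circle from $\TT$ by inserting an interval at each point of the orbit of
$x_*$. Map it to $\Lambda(F)$ by the obvious bijection, increasing and affine on
the inserted intervals. This bijection is continuous: at the points with trivial
fibres because $\Lambda(F)$ is closed, and at the others by the one-sided limits
above. Hence $\Lambda(F)$ is a Jordan curve.

The iterates of $J$ lie in distinct fibres, so they are pairwise disjoint. An
orbit enters the open arc interior to $J$ at most once, and cannot be dense.
\end{proof}

\section{The average Jacobian}

\begin{proof}[Proof of Theorem B]
Every invariant measure is carried by $\Lambda(F)$. The restriction of $F$ to
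this curve is a circle homeomorphism without periodic points, so it has a unique
invariant probability measure $\mu$. Birkhoff averages of continuous functions
therefore converge uniformly on $\Lambda(F)$.

If $\int\log\partial_yP\,d\mu\neq0$, then the length of $F^n(J)$ grows
exponentially in one of the two time directions. This is impossible in $\bA$. The
same argument, applied to the length of $f^n(\TT)$, shows that
$\int\log f'\,d\mu=0$. Since $DF$ is triangular, these two integrals are the
Lyapunov exponents, and their sum is the logarithm of the average Jacobian.
\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:R}}\label{app}

The proof uses only the weights and the geometry of the two even connections. So
it applies equally to $F$, to $F_\Theta$ and to the model.

For $j=2,4$, $|\Re t|<1$ and $|\Im t|<\eta$, put
\[
 S(x^j_m(t))=\chi(t)\,\psi_j(t)\,\omega^j_{m+1}(t),\qquad
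 \sigma(x^j_m(t))=
 \frac{\bar\partial\chi(t)\,\psi_j(t)\,\omega^j_{m+1}(t)}
 {\overline{(x^j_m)'(t)}},
\]
and extend $S$ and $\sigma$ by zero. Off the exceptional set described in the
lemma we have $\bar\partial S=\sigma$, so $R^0\psi=S-\cC\sigma$ is holomorphic
there. An orbit $x_n^j(t)$ meets the support of $S$ only at times
$n\equiv m\bmod q$. Since $\sum\chi(t+l)=1$, we get $\cM S=\psi$.

The remainder $\cM\cC\sigma$ is defined on a cylinder $\bS_{\eta'}$ with
$\eta<\eta'<h$, and is bounded there by $C\|\psi\|$. Its
$\bar\partial$-derivative is $\psi\sum_l\bar\partial\chi(\cdot+l)=0$, where $\psi$
is extended by zero. So it is holomorphic on $\bS_{\eta'}$. Its Fourier series,
truncated at a degree independent of $\psi$, therefore approximates it on
$\bS_\eta$ within $\|\psi\|/4$.

We claim that any pair $(p_2,p_4)$ of trigonometric polynomials can be uniformly
approximated on $\bS_\eta$ by $\cM v$, with $v$ a trigonometric polynomial. The
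closures of the sets $x_n^j(\{|\Im t|\le\eta\})$, for $0\le n<q$ and $j=2,4$, are
$2q$ disjoint closed topological discs. The entire function
\[
 E(t)=\pi^{-1/2}\int_{-1/2}^{1/2}e^{-(t+s)^2}\,ds
\]
satisfies $\sum_lE(t+l)=1$, and decays faster than any exponential along the
strip. Define $v(x_m^j(t))=E(t)\,p_j(t)\,\omega^j_{m+1}(t)$ on two of the discs,
and $v=0$ on the others. This function is continuous on the discs and holomorphic
inside them, and $\cM v=(p_2,p_4)$. The claim follows from Mergelyan's theorem.

Consequently, there is a finite rank operator $R'$ with values in trigonometric
polynomials such that
\[
 \cM(R^0+R')=\mathrm{id}-A,\qquad\|A\|\le\tfrac12,
\]
where $A$ takes values in holomorphic functions. Averaging $R'$ with its
conjugate, we may assume that it preserves reality. Put
$R=(R^0+R')(\mathrm{id}-A)^{-1}$. Since $(\mathrm{id}-A)^{-1}\psi-\psi$ is
holomorphic, no new singularities appear.

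For a perturbed base, define $\tilde S$ and $\tilde\sigma$ by the same formulas,
using the perturbed points $\tilde x_m^j(t)$. Keep $R'$ and $A$ unchanged. Along
the perturbed orbits the sum of $\tilde S$ is again exactly $\psi$. Write
$\cC\tilde\sigma$ as an integral in the variable $t$. Its kernel converges in
$L^1$ to that of $\cC\sigma$, uniformly in $x$. So
$\cC\tilde\sigma-\cC\sigma=o(1)\|\psi\|$. The functions $\cC\sigma$ and $R'\psi$
are equicontinuous for $\|\psi\|\le1$. The perturbed orbits converge on bounded
time intervals, and the tails of the sums are uniformly exponentially small.
Hence $\cM\tilde R\psi=\psi+o(1)\|\psi\|$. \qed

\begin{thebibliography}{ABDPR}

\bibitem[AB]{AB} L.~Ahlfors and L.~Bers, \emph{Riemann's mapping theorem for
variable metrics}, Ann. of Math. \textbf{72} (1960), 385--404.

\bibitem[ABDPR]{ABDPR} M.~Astorg, X.~Buff, R.~Dujardin, H.~Peters and J.~Raissy,
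\emph{A two-dimensional polynomial mapping with a wandering Fatou component},
Ann. of Math. \textbf{184} (2016), 263--313.

\bibitem[AK]{AK} D.~Anosov and A.~Katok, \emph{New examples in smooth ergodic
theory. Ergodic diffeomorphisms}, Trans. Moscow Math. Soc. \textbf{23} (1970).

\bibitem[BB]{BB} P.~Berger and S.~Biebler, \emph{Emergence of wandering stable
components}, J. Amer. Math. Soc. \textbf{36} (2023), 397--482.

\bibitem[BCJL]{BCJL} F.~B\'eguin, S.~Crovisier, T.~J\"ager and F.~Le~Roux,
\emph{Denjoy constructions for fibered homeomorphisms of the torus}, Trans. Amer.
Math. Soc. \textbf{361} (2009), 5851--5883.

\bibitem[dCLM]{dCLM} A.~de~Carvalho, M.~Lyubich and M.~Martens,
\emph{Renormalization in the H\'enon family, I: universality but non-rigidity},
J. Stat. Phys. \textbf{121} (2005), 611--669.

\bibitem[Den]{Den} A.~Denjoy, \emph{Sur les courbes d\'efinies par les
\'equations diff\'erentielles \`a la surface du tore}, J. Math. Pures Appl.
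\textbf{11} (1932), 333--375.

\bibitem[Dou]{Dou} A.~Douady, \emph{Does a Julia set depend continuously on the
polynomial?}, Proc. Sympos. Appl. Math. \textbf{49} (1994), 91--138.

\bibitem[For]{For} O.~Forster, \emph{Lectures on Riemann surfaces}, Springer,
1981.

\bibitem[Gam]{Gam} T.~Gamelin, \emph{Uniform algebras}, Prentice-Hall, 1969.

\bibitem[GL]{GL} D.~Gaidashev and D.~Lilja, \emph{Universality but no rigidity
for two-dimensional perturbations of almost commuting pairs}, arXiv preprint,
2022.

\bibitem[GY]{GY} D.~Gaidashev and M.~Yampolsky, \emph{Renormalization of almost
commuting pairs}, Invent. Math. \textbf{221} (2020), 203--236.

\bibitem[Ha1]{Hall1} G.~R.~Hall, \emph{A $C^\infty$ Denjoy counterexample},
Ergodic Theory Dynam. Systems \textbf{1} (1981), 261--272.

\bibitem[Ha2]{Hall2} G.~R.~Hall, \emph{Bifurcation of an attracting invariant
circle: a Denjoy attractor}, Ergodic Theory Dynam. Systems \textbf{3} (1983),
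87--118.

\bibitem[Her]{Her} M.~Herman, \emph{Sur les courbes invariantes par les
diff\'eomorphismes de l'anneau, I}, Ast\'erisque \textbf{103--104} (1983).

\bibitem[KMW]{KMW} D.~Kong, J.~E.~Massetti and L.~Wang, \emph{Quantitative
persistence and regularity of invariant graphs for dissipative twist maps},
arXiv:2610.35068.

\bibitem[Yo1]{Yoc1} J.-C.~Yoccoz, \emph{Il n'y a pas de contre-exemple de Denjoy
analytique}, C. R. Acad. Sci. Paris \textbf{298} (1984), 141--144.

\bibitem[Yo2]{Yoc2} J.-C.~Yoccoz, \emph{Analytic linearization of circle
diffeomorphisms}, Lecture Notes in Math. \textbf{1784}, Springer, 2002,
125--173.

\end{thebibliography}

\end{document}
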